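\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}{Algorithm}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fE}{\mathfrak{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}
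\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\jmp}{jmp}
\DeclareMathOperator{\Refine}{Refine}

\title[Instance optimality of the ANFEM]
{Instance optimality of the adaptive nonconforming linear element
method for the Stokes problem with bulk or maximum marking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the standard adaptive nonconforming linear element method
for the Stokes problem is instance optimal in every space dimension. The
total error on each computed mesh is at most the best total error on any
bisection mesh that has fewer elements by a fixed factor. This holds for
bulk marking with every parameter in $(0,1)$, and for unmodified maximum
marking with every parameter in $(0,1]$. One bisection per marked element
suffices, and there is no coarsening. We first write all discrete velocity
gradients as orthogonal projections of one field. We then show that these
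projections almost commute with slowly varying Haar multipliers, and deduce
a maximal inequality for the indicators on nested meshes. The marked
elements are counted by means of common coarsenings. The same theorem is
proved for the conforming linear element for the Poisson equation.
\end{abstract}
\maketitle

\section{Introduction}

Two notions of optimality are in use for adaptive finite element methods.
A method is \emph{rate optimal} if it attains every algebraic rate that the
best meshes attain. It is \emph{instance optimal} if, for every right-hand
side and at every step, its error is bounded by a multiple of the error on
any mesh with proportionally fewer elements. The second property implies
the first and involves no approximation class. This paper concerns the
second property for the Crouzeix--Raviart element \cite{CR} for the Stokes
problem.

For the Poisson equation, rate optimality with D\"orfler's bulk marking
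\cite{Doerfler} was obtained with a coarsening step in \cite{BDD}, and
without one in \cite{Stevenson07,CKNS}. For the nonconforming linear element
for the two-dimensional Stokes problem it is the main theorem of Hu and Xu
\cite{HuXu}. See also \cite{BeckerMao,CPR}, and \cite{CGS} for discrete
reliability in higher dimensions. These results without coarsening need a
small bulk parameter, and the axioms of adaptivity \cite{CFPP} alone cannot
remove this restriction \cite{DK}. Diening and Storn \cite{DS} recently
removed it for conforming elements for the Poisson equation. Their
conclusion is rate optimality.

Instance optimality without coarsening was proved by Diening, Kreuzer and
Stevenson \cite{DKS}. Kreuzer and Schedensack \cite{KS} extended it to the
nonconforming linear element for the Poisson and Stokes problems. Both
papers are two-dimensional, and both use a \emph{modified} maximum strategy
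which accumulates indicators along refinement closures. The extension to
higher dimensions is stated as open in \cite{KS}. For the unmodified maximum
strategy and the Poisson equation, Li \cite{Li} proved rate optimality in
any dimension, provided that a node is created inside every face of a marked
element. With one bisection per marked element, the bound in \cite{Li} loses
a logarithmic factor. As far as we know, instance optimality has not been
established for the standard loop with either of the two standard marking
rules, even in two dimensions.

We establish it for both rules, in every dimension $d\ge2$. Let $\cT_k$ be
the computed meshes. Let $\err(\cT)$ be the error of the discrete velocity
and pressure on $\cT$, and let $\fE(\cT)$ be the best approximation error,
both including the data oscillation. Theorem \ref{thm:main} provides a
constant $C$, independent of the right-hand side, such that
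\[
 \err(\cT_k)\le\fE(\cT)\qquad\text{for every conforming bisection mesh $\cT$
 with }\#\cT\le\#\cT_k/C .
\]
The bulk parameter may be any number in $(0,1)$, and the parameter of the
maximum strategy any number in $(0,1]$. Neither range can be enlarged
(Remark \ref{rem:sharp}). For $d=2$ and bulk marking, the algorithm and the
estimator are those of \cite{HuXu}. The proof also covers the conforming
linear element for the Poisson equation. For that element it strengthens
the results of \cite{DS,Li} to instance optimality and removes the
logarithm in \cite{Li}. We assume exact solution of the discrete problems,
and we do not treat elements of higher order.

There are three main ingredients. The first is an exact orthogonality. A
single matrix field represents the load on all the non-nested discrete
spaces, and the method is thereby reduced to a nested family of orthogonal
projections. The second is a new comparison mesh. The usual analysis compares
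the current mesh with its overlay with a competitor, and so counts the
elements of the competitor again at every step. We first replace the
competitor by its finest common coarsening with a \emph{later} adaptive
mesh. Each bisection of the competitor is then counted only a bounded number
of times. The error on a common coarsening is controlled by localization of
the best approximation error, in the spirit of Veeser \cite{Veeser} and of
the lower diamond estimate of \cite{DKS}. For large bulk parameters we also
need the property that Diening and Storn \cite{DS} call estimator
concentration, which we prove for the present method by a commutator
estimate. The third ingredient is a maximal inequality, which replaces the
discrete efficiency that a single bisection does not provide. The dyadic
argument of Rademacher and Menshov, which is used in \cite{Li}, costs a
power of the logarithm of the number of steps. We apply it separately at
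each position and scale, where this cost is outweighed by an exponential
gain.

Section \ref{sec:method} describes the method. Section \ref{sec:orth}
contains the orthogonality, and Section \ref{sec:conv} the linear
convergence. The concentration of the estimator is proved in Section
\ref{sec:conc}, and the maximal inequality in Section \ref{sec:max}. The
main theorem follows in Section \ref{sec:opt}. Appendix \ref{app} treats the
conforming element.

\section{The adaptive nonconforming method}\label{sec:method}

Let $\Om\subset\R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain.
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and the norm
of $L^2(\Om)$, and $\|\cdot\|_\omega$ for the norm of $L^2(\omega)$.
Operator norms are also denoted by $\|\cdot\|$.

Let $\cT_0$ be a conforming triangulation of $\Om$ into closed simplices.
We refine by newest vertex bisection, in Maubach's form if $d\ge3$. The
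initial labelling either satisfies the matching condition of
\cite{BDD,Stevenson08} or is the one of \cite{DGS}, which exists for every
$\cT_0$. Let $\cK$ be the set of all simplices obtained from $\cT_0$ by zero
or more bisections, and let $\bT$ be the set of conforming meshes made of
them. For $\cT\in\bT$, let $\cB(\cT)\subset\cK$ be the set of simplices that
are bisected on the way from $\cT_0$ to $\cT$. Then
\begin{equation}\label{eq:count}
 \#\cB(\cT)=\#\cT-\#\cT_0 .
\end{equation}
We write $\cT\le\cT'$ if $\cB(\cT)\subset\cB(\cT')$. For $\cM\subset\cT$,
let $\Refine(\cT,\cM)$ be the coarsest $\cT'\in\bT$ with $\cT'\ge\cT$ and
$\cM\subset\cB(\cT')$. We use the following facts
\cite{BDD,Stevenson08,DKS,DGS}.
\begin{enumerate}
\item[(M1)] The simplices in $\cK$ are uniformly shape regular.
\item[(M2)] For each $\ell\ge0$, the simplices of generation $d\ell$ form a
mesh $\cU_\ell\in\bT$.
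\item[(M3)] For $\cT,\cT'\in\bT$ there are meshes $\cT\vee\cT'$ and
$\cT\wedge\cT'$ in $\bT$ whose sets of bisected simplices are
$\cB(\cT)\cup\cB(\cT')$ and $\cB(\cT)\cap\cB(\cT')$, respectively.
\item[(M4)] If $\cT_{j+1}=\Refine(\cT_j,\cM_j)$ for $0\le j<k$, then
$\#\cT_k-\#\cT_0\le C\sum_{j<k}\#\cM_j$, with $C$ depending only on $\cT_0$.
\end{enumerate}
Every element of $\cT\wedge\cT'$ belongs to $\cT$ or to $\cT'$.

The notation $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means
$a\lesssim b\lesssim a$. Unless we say otherwise, $C$ depends only on the
labelled mesh $\cT_0$ and on the viscosity. No constant depends on the load.

Set $h_K=|K|^{1/d}$, and let $h_\cT$ be the corresponding piecewise constant
function. The \emph{level} of a simplex $K$ of generation $i$ is
$\ell(K)=\lfloor i/d\rfloor$, so $h_K\approx2^{-\ell(K)}$. For $K\in\cT$, let
$\cT(K)$ be the set of elements of $\cT$ that meet $K$. Their number is
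uniformly bounded, and their levels differ from $\ell(K)$ by at most a fixed
integer $c_0$.

\subsection{The Stokes problem and its discretization}
Let $V=H_0^1(\Om)^d$, $Q=L^2_0(\Om)$, $\mu>0$ and $0\ne g\in L^2(\Om)^d$.
The velocity and the pressure $(u,p)\in V\times Q$ satisfy
\begin{equation}\label{eq:stokes}
 \mu(\na u,\na v)+(\dv v,p)+(\dv u,q)=(g,v)\quad\text{for all }(v,q)\in V\times Q.
\end{equation}
We recall that for each $q\in Q$ there is $w\in V$ with
\begin{equation}\label{eq:bog}
 \dv w=q,\qquad\|\na w\|\lesssim\|q\|;
\end{equation}
see \cite[Section III.3]{Galdi}. By (M1), the same holds with a uniform
constant when $\Om$ is replaced by any $K\in\cK$.

The space $V_\cT$ consists of the piecewise affine vector fields whose face
means agree across interior faces and vanish on boundary faces. The space
$Q_\cT$ consists of the piecewise constant functions in $Q$. With the
elementwise operators $\na_\cT$ and $\dv_\cT$, the discrete solution
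$(u_\cT,p_\cT)\in V_\cT\times Q_\cT$ is defined by
\begin{equation}\label{eq:discrete}
 \mu(\na_\cT u_\cT,\na_\cT v)+(\dv_\cT v,p_\cT)+(\dv_\cT u_\cT,q)=(g,v)
\end{equation}
for all $(v,q)\in V_\cT\times Q_\cT$. We put $Z=\{v\in V:\dv v=0\}$ and
$Z_\cT=\{v\in V_\cT:\dv_\cT v=0\}$.

Let $\Pi_\cT$ be the $L^2$ projection onto piecewise constants, and let
$I_\cT:V\to V_\cT$ be the interpolation that preserves face means. Face
bubbles show that $I_\cT$ is onto. Integration by parts and the Poincar\'e
inequality give
\begin{equation}\label{eq:interp}
 \na_\cT I_\cT v=\Pi_\cT\na v,\qquad
 \|v-I_\cT v\|_K\lesssim h_K\|\na v-\Pi_\cT\na v\|_K\quad(K\in\cT).
\end{equation}
In particular $I_\cT Z\subset Z_\cT$.

\subsection{The error estimator}
Let $w$ be a piecewise constant matrix field, extended by zero outside
$\Om$. With $[w]$ its jump and $\nu$ the unit normal on $\pa K$, define
\[
 \jmp(w,K)^2=h_K\|[w](\id-\nu\otimes\nu)\|_{\pa K}^2,\qquad
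 \jmp(w,\cS)^2=\sum_{K\in\cS}\jmp(w,K)^2 .
\]
If $w$ is piecewise constant on $\cT\in\bT$, scaling shows that
\begin{equation}\label{eq:inverse}
 \jmp(w,\cT)\lesssim\|w\|.
\end{equation}
The indicators and the estimator are
\[
 \eta_\cT(K)=h_K\|g\|_K+\jmp(\na_\cT u_\cT,K),\qquad
 \eta_\cT(\cS)^2=\sum_{K\in\cS}\eta_\cT(K)^2,\qquad\eta_\cT=\eta_\cT(\cT).
\]
With $\osc(\cT)=\|h_\cT(g-\Pi_\cT g)\|$, the total error and the best total
error are given by
\begin{align*}
 \err(\cT)^2&=\|\na_\cT(u-u_\cT)\|^2+\|p-p_\cT\|^2+\osc(\cT)^2,\\
 \fE(\cT)^2&=\min_{(v,q)\in V_\cT\times Q_\cT}
   \big(\|\na_\cT(u-v)\|^2+\|p-q\|^2\big)+\osc(\cT)^2 .
\end{align*}
By \eqref{eq:interp}, the minimum is attained at $(I_\cT u,\Pi_\cT p)$.

\subsection{The adaptive algorithm}
Let $n_\theta(\cT)$ be the least cardinality of a set $\cS\subset\cT$ with
$\eta_\cT(\cS)^2\ge\theta\eta_\cT^2$.

\begin{algorithm}[ANFEM]\label{alg}
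Fix one of the two rules {\rm(B)} and {\rm(X)} below, together with its
parameters. For $k=0,1,2,\dots$ do the following.
\begin{enumerate}
\item Solve \eqref{eq:discrete} on $\cT_k$.
\item Compute $\eta_{\cT_k}(K)$ for all $K\in\cT_k$.
\item Choose a nonempty set $\cM_k\subset\cT_k$ according to the rule.
 \begin{enumerate}
 \item[\rm(B)] Bulk marking, with $0<\theta<1$ and $C_{\rm mark}\ge1$:
 \[
  \eta_{\cT_k}(\cM_k)^2\ge\theta\eta_{\cT_k}^2,\qquad
  \#\cM_k\le C_{\rm mark}\,n_\theta(\cT_k).
 \]
 \item[\rm(X)] Maximum marking, with $0<\vartheta\le1$:
 \[
  \eta_{\cT_k}(K)\ge\vartheta\max_{K'\in\cT_k}\eta_{\cT_k}(K')
  \quad\text{for all }K\in\cM_k .
 \]
 \end{enumerate}
\item Set $\cT_{k+1}=\Refine(\cT_k,\cM_k)$.
\end{enumerate}
\end{algorithm}

A stopping criterion only truncates the sequence, so we omit it. Rule (X)
includes the usual maximum strategy, which marks all elements above the
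threshold. It also includes marking a single largest indicator.

\section{Orthogonality}\label{sec:orth}

In this section we express the method through orthogonal projections onto
nested spaces. Let $H=L^2(\Om)^{d\times d}$ and $H_\cT=\Pi_\cT H$, and set
\[
 Y=(\na Z)^\perp\subset H,\qquad Y_\cT=Y\cap H_\cT .
\]
Let $P$ and $P_\cT$ be the orthogonal projections onto $Y$ and $Y_\cT$. Then
$G=1-P$ projects onto $\na Z$. Unlike the spaces $Z_\cT$, the spaces $Y_\cT$
increase under refinement.

We need a divergence-free conforming companion. Operators of this kind are
known; see \cite{VZ}.

\begin{lemma}\label{lem:comp}
For each $v\in Z_\cT$ there is $J_\cT v\in Z$ with $I_\cT J_\cT v=v$ and
\[
 \|\na(v-J_\cT v)\|_K\lesssim\jmp(\na_\cT v,\cT(K))\quad\text{for all }K\in\cT .
\]
In particular $\|\na J_\cT v\|\lesssim\|\na_\cT v\|$.
\end{lemma}

\begin{proof}
Let $v_1\in V$ be the continuous piecewise affine field obtained by
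averaging the values of $v$ at each interior vertex. The jumps of $v$ have
mean zero, so they are controlled by their tangential derivatives. The
standard estimate for nodal averaging \cite{Brenner} therefore reads
\begin{equation}\label{eq:average}
 h_K^{-1}\|v-v_1\|_K+\|\na(v-v_1)\|_K\lesssim\jmp(\na_\cT v,\cT(K)).
\end{equation}
Add face bubbles to $v_1$ to obtain $v_2\in V$ with the same face means as
$v$. By scaling, \eqref{eq:average} also holds for $v_2$. On each $K$, the
function $\dv v_2=\dv(v_2-v)$ has mean zero. By \eqref{eq:bog} on $K$, it
equals $\dv w_K$ for some $w_K\in H_0^1(K)^d$ with
$\|\na w_K\|_K\lesssim\|\na(v_2-v)\|_K$. Take $J_\cT v=v_2-\sum_Kw_K$. The
last assertion follows from \eqref{eq:inverse}.
\end{proof}

\begin{lemma}\label{lem:angle}
The orthogonal complement of $Y_\cT$ in $H_\cT$ is $\na_\cT Z_\cT$. For all
$z\in H_\cT$,
\begin{align}
 \|z-P_\cT z\|&\lesssim\|Gz\|,\label{eq:angle}\\
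 \|Pz-P_\cT z\|&\lesssim\jmp(z-P_\cT z,\cT).\label{eq:rel}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:interp} and Lemma \ref{lem:comp},
$\Pi_\cT\na Z=\na_\cT Z_\cT$. This proves the first assertion. Write
$z-P_\cT z=\na_\cT v$ with $v\in Z_\cT$. Then
\[
 \|\na_\cT v\|^2=(z,\na_\cT v)=(z,\na J_\cT v)=(Gz,\na J_\cT v)
 \lesssim\|Gz\|\,\|\na_\cT v\|,
\]
which is \eqref{eq:angle}. Since $Pz-P_\cT z=P\na_\cT(v-J_\cT v)$, Lemma
\ref{lem:comp} gives \eqref{eq:rel}.
\end{proof}

For $K\in\cK$, let $W_K\subset H$ consist of the fields that vanish outside
$K$, are constant on both children of $K$, and have mean zero. This yields
the orthogonal Haar decompositions
\begin{equation}\label{eq:haar}
 H=H_{\cT_0}\oplus\bigoplus_{K\in\cK}W_K,\qquad
 H_\cT=H_{\cT_0}\oplus\bigoplus_{K\in\cB(\cT)}W_K .
\end{equation}

\begin{lemma}[Representation of the discrete velocity]\label{lem:gamma}
There are $\gamma\in H$ and $y\in Y$, independent of the mesh, such that
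for all $\cT\in\bT$ and $K\in\cT$,
\begin{gather}
 \mu\na u=\gamma-y,\qquad
 \mu\na_\cT u_\cT=\Pi_\cT\gamma-P_\cT y,\label{eq:rep}\\
 \|\gamma-\Pi_\cT\gamma\|_K\lesssim h_K\|g\|_K .\label{eq:gamma}
\end{gather}
\end{lemma}

\begin{proof}
For $v\in V$ and $K\in\cK$, let $v_K$ be the face mean interpolant of $v$ on
the two children of $K$ minus the face mean interpolant on $K$, extended by
zero. The piecewise gradient $w_K$ of $v_K$ is the component of $\na v$ in
$W_K$. Each child contains a whole face of $K$, and $v_K$ has mean zero on
that face. Hence $\|v_K\|\lesssim h_K\|w_K\|$. So $(g,v_K)$ is a linear
function of $w_K$, and there is $\gamma_K\in W_K$ with
\[
 (g,v_K)=(\gamma_K,\na v)\quad\text{for all }v\in V,\qquad
 \|\gamma_K\|\lesssim h_K\|g\|_K .
\]
Choose $\gamma_0\in H_{\cT_0}$ with $(\gamma_0,\na_{\cT_0}v)=(g,v)$ for all
$v\in V_{\cT_0}$, and put $\gamma=\gamma_0+\sum_{K\in\cK}\gamma_K$. The sum
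of $h_{K'}^2\|g\|_{K'}^2$ over the descendants $K'$ lying $i$ generations
below $K$ is $2^{-2i/d}h_K^2\|g\|_K^2$. Thus the series converges and
\eqref{eq:gamma} holds.

From $I_\cT v=I_{\cT_0}v+\sum_{K\in\cB(\cT)}v_K$ we get
$(g,I_\cT v)=(\Pi_\cT\gamma,\na v)=(\gamma,\na_\cT I_\cT v)$. Hence
$(g,v)=(\gamma,\na_\cT v)$ for all $v\in V_\cT$. Taking $\cT=\cU_\ell$ and
$\ell\to\infty$, we also get $(g,v)=(\gamma,\na v)$ for all $v\in V$. Test
\eqref{eq:stokes} with $Z$ and \eqref{eq:discrete} with $Z_\cT$. By Lemma
\ref{lem:angle}, the result is $\mu\na u=G\gamma$ and
$\mu\na_\cT u_\cT=(\Pi_\cT-P_\cT)\gamma$. Take $y=P\gamma$.
\end{proof}

\begin{lemma}[Representation of the residual]\label{lem:res}
For each $\cT\in\bT$ there is $f_\cT\in H$ with
\[
 Pf_\cT=y-P_\cT y,\qquad\Pi_\cT f_\cT=0,\qquad\|f_\cT\|\lesssim\eta_\cT,\qquad
 \max_{K\in\cT}\|f_\cT\|_K\lesssim\max_{K\in\cT}\eta_\cT(K).
\]
\end{lemma}

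\begin{proof}
Put $f_\cT=\gamma-P_\cT y-\mu\na J_\cT u_\cT$. The first property follows
from $y=P\gamma$. By \eqref{eq:rep},
$f_\cT=(\gamma-\Pi_\cT\gamma)+\mu\na_\cT(u_\cT-J_\cT u_\cT)$. Now
\eqref{eq:interp}, \eqref{eq:gamma} and Lemma \ref{lem:comp} give
$\Pi_\cT f_\cT=0$ and $\|f_\cT\|_K\lesssim\eta_\cT(\cT(K))$.
\end{proof}

We measure the error by the positive quantity $\cG(\cT)$ defined by
\[
 \cG(\cT)^2=\|y-P_\cT y\|^2+\|h_\cT g\|^2 .
\]
For $\cT\le\cT'$, Pythagoras' theorem gives
\[
 \cG(\cT)^2-\cG(\cT')^2\ge\|(P_{\cT'}-P_\cT)y\|^2
  +(1-2^{-2/d})\sum_{K\in\cT\setminus\cT'}h_K^2\|g\|_K^2 .
\]
So $\cG$ does not increase under refinement. Since
$(\Pi_{\cT'}-\Pi_\cT)\gamma$ vanishes on the elements of $\cT\cap\cT'$, it
also follows from \eqref{eq:rep} and \eqref{eq:gamma} that
\begin{equation}\label{eq:orth}
 \|\na_{\cT'}(u_{\cT'}-u_\cT)\|^2\lesssim\cG(\cT)^2-\cG(\cT')^2 .
\end{equation}

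The equivalence of $\eta_\cT$, $\err(\cT)$ and $\fE(\cT)$ is known; see
\cite{HuXu} for $d=2$. We include a short proof that also covers $\cG$.

\begin{lemma}\label{lem:equiv}
For all $\cT\in\bT$ we have
$\eta_\cT\approx\cG(\cT)\approx\err(\cT)\approx\fE(\cT)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:angle} to $z=\Pi_\cT y$, for which $Gz=G(\Pi_\cT y-y)$. This
gives
\begin{equation}\label{eq:local}
 \|y-\Pi_\cT y\|\le\|y-P_\cT y\|\le\|y-P_\cT\Pi_\cT y\|\lesssim\|y-\Pi_\cT y\|.
\end{equation}
By Lemma \ref{lem:gamma}, $\|\na_\cT(u-u_\cT)\|\lesssim\cG(\cT)$. For $v\in V$,
\[
 (p-p_\cT,\dv v)=(g,v-I_\cT v)-\mu(\na_\cT(u-u_\cT),\na v).
\]
With \eqref{eq:bog} and \eqref{eq:interp} we obtain
$\fE(\cT)\le\err(\cT)\lesssim\cG(\cT)$.

Let $\sigma=\mu\na u+p\id$. For $v\in H_0^1(K)^d$ we have
$(g,v)=(\sigma-\Pi_\cT\sigma,\na v)$. Taking for $v$ the element bubble
times $\Pi_\cT g$, we find $\|h_\cT g\|\lesssim\fE(\cT)$. Then
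\eqref{eq:local}, \eqref{eq:gamma} and $y=\gamma-\mu\na u$ give
$\cG(\cT)\lesssim\fE(\cT)$.

Lemma \ref{lem:res} gives $\cG(\cT)\lesssim\eta_\cT$. Finally, let $v\in V$
and $v_\cT\in V_\cT$. The jumps of $v_\cT$ are those of $v_\cT-v$, and they
have mean zero on every face. An inverse estimate on the faces and the trace
and Poincar\'e inequalities yield
\begin{equation}\label{eq:eff}
 \jmp(\na_\cT v_\cT,K)^2\lesssim\sum_{K'\in\cT(K)}\|\na(v-v_\cT)\|_{K'}^2 .
\end{equation}
With $v=u$ and $v_\cT=u_\cT$, this shows $\eta_\cT\lesssim\cG(\cT)$.
\end{proof}

\begin{lemma}[Common coarsening]\label{lem:meet}
For all $\cT,\cT'\in\bT$,
\[
 \cG(\cT\wedge\cT')\lesssim\cG(\cT)+\cG(\cT').
\]
\end{lemma}

\begin{proof}
By \eqref{eq:local},
$\cG(\cT)^2\approx\sum_{K\in\cT}(\|y-\bar y_K\|_K^2+h_K^2\|g\|_K^2)$, where
$\bar y_K$ is the mean of $y$ on $K$. Each summand depends only on $K$, and
each element of $\cT\wedge\cT'$ lies in $\cT$ or in $\cT'$.
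\end{proof}

\section{The linear convergence of the ANFEM}\label{sec:conv}

Linear convergence under bulk marking follows from \eqref{eq:orth} by the
argument of \cite{CKNS}. We isolate its elementary part, which is used again
in Section \ref{sec:conc}.

\begin{lemma}\label{lem:seq}
Let $a_i,s_i\ge0$, with $a_i$ nonincreasing. Suppose that, for some $0\le q<1$
and $C>0$,
\[
 a_i\le Cs_i,\qquad s_{i+1}\le qs_i+C(a_i^2-a_{i+1}^2)^{1/2}\quad\text{for all }i.
\]
Then $s_{i+n}\le C'\alpha^ns_i$, where $C'$ and $\alpha<1$ depend only on $q$
and $C$.
\end{lemma}

\begin{proof}
Young's inequality gives $s_{i+1}^2\le q's_i^2+C''(a_i^2-a_{i+1}^2)$ with
$q'<1$. Hence $F_i=s_i^2+C''a_i^2$ satisfies $F_{i+1}\le F_i-(1-q')s_i^2$.
It remains to note that $s_i^2\le F_i\le(1+C''C^2)s_i^2$.
\end{proof}

For $\cT\in\bT$, extend the indicators to all descendants of its elements by
\[
 \zeta_\cT(K)=h_K\|g\|_K+\jmp(\na_\cT u_\cT,K),\qquad K\in\cK\setminus\cB(\cT).
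\]
The field $\na_\cT u_\cT$ does not jump between the children $K_1,K_2$ of
such a $K$. By Minkowski's inequality,
\begin{equation}\label{eq:reduction}
 \zeta_\cT(K_1)^2+\zeta_\cT(K_2)^2\le2^{-1/d}\zeta_\cT(K)^2 .
\end{equation}

\begin{theorem}\label{thm:linear}
Let $0<\theta\le1$, and let $\cT^0\le\cT^1\le\cdots$ be meshes in $\bT$ with
$\eta_{\cT^i}(\cT^i\setminus\cT^{i+1})^2\ge\theta\eta_{\cT^i}^2$ for all $i$.
Then $\cG(\cT^{i+n})\le C\alpha^n\cG(\cT^i)$, where $C$ and $\alpha<1$ depend
only on $\cT_0$, $\mu$ and $\theta$.
\end{theorem}

\begin{proof}
By \eqref{eq:reduction} and \eqref{eq:inverse},
\[
 \eta_{\cT^{i+1}}\le\big(1-(1-2^{-1/d})\theta\big)^{1/2}\eta_{\cT^i}
 +C\|\na_{\cT^{i+1}}(u_{\cT^{i+1}}-u_{\cT^i})\|.
\]
In view of \eqref{eq:orth} and Lemma \ref{lem:equiv}, Lemma \ref{lem:seq}
applies with $a_i=\cG(\cT^i)$ and $s_i=\eta_{\cT^i}$.
\end{proof}

\section{The concentration of the estimator}\label{sec:conc}

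In this section we show that the projections $P_\cT$ act almost locally in
scale and position, uniformly in $\cT$. We call the elements of
$\cC=\bigcup_{\ell\ge0}\cU_\ell$ \emph{cells}. Two cells are \emph{adjacent}
if they intersect and their levels differ by at most one. This makes $\cC$ a
connected graph of bounded degree. For $K\in\cK$, let $\hat K$ be the cell of
level $\ell(K)$ that contains $K$. Each cell equals $\hat K$ for fewer than
$2^d$ simplices $K$. Define
\[
 E_0=0,\qquad E_\ell=\Pi_{\cU_\ell}\ \ (\ell\ge1),\qquad
 \Delta_\ell=E_{\ell+1}-E_\ell,\qquad
 \Delta_R=\mathbf 1_R\Delta_\ell\ \ (R\in\cU_\ell).
\]
The $\Delta_R$, $R\in\cC$, are mutually orthogonal projections on $H$ whose
sum is the identity. By \eqref{eq:haar} they commute with every $\Pi_\cT$,
and $W_K$ lies in the range of $\Delta_{\hat K}$. Splitting a bounded
operator $B$ on $H$ into block diagonals, we have
\begin{equation}\label{eq:block}
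 \|B\|\le\sum_{i\in\mathbb Z}\ \sup_{\ell-\ell'=i}\|\Delta_\ell B\Delta_{\ell'}\|.
\end{equation}

The first lemma plays the role that fractional Sobolev stability of the Ritz
projection plays in \cite{DS}. Its second half uses the conjugation argument
of Combes and Thomas \cite{CT}.

\begin{lemma}[Decay across levels]\label{lem:level}
There is $\eps\in(0,1)$ such that, for all $n,r\ge0$ and $\cT\in\bT$,
\[
 \|(1-E_{n+r})GE_n\|+\|(1-E_{n+r})P_\cT E_n\|\lesssim2^{-\eps r}.
\]
\end{lemma}

\begin{proof}
We may assume $n\ge1$. Let $z\in H_{\cU_n}$, and for $\ell\ge n$ put
\[
 z_\ell=z-P_{\cU_\ell}z,\qquad a_\ell=\|Pz-P_{\cU_\ell}z\|,\qquad
 s_\ell=\jmp(z_\ell,\cU_\ell).
\]
Then $a_\ell\lesssim s_\ell$ by \eqref{eq:rel}. Moreover
$\jmp(z_\ell,\cU_{\ell+1})=2^{-1/2}s_\ell$ and
$\|z_{\ell+1}-z_\ell\|^2=a_\ell^2-a_{\ell+1}^2$. By \eqref{eq:inverse} and
Lemma \ref{lem:seq}, there is $\eps_0\in(0,1)$ with
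\[
 \|(1-E_{n+r})Gz\|=\|(1-E_{n+r})Pz\|\le a_{n+r}
 \lesssim2^{-\eps_0r}s_n\lesssim2^{-\eps_0r}\|z\|.
\]
This proves the bound for $G$. Since $G$ is self-adjoint, it also gives
$\|\Delta_\ell G\Delta_{\ell'}\|\lesssim2^{-\eps_0|\ell-\ell'|}$.

The self-adjoint operator $B=\Pi_\cT G\Pi_\cT$ vanishes on $Y_\cT$ and on
$H_\cT^\perp$. By \eqref{eq:angle}, its spectrum on $H_\cT\ominus Y_\cT$ lies
in $[c,1]$, with $c>0$ independent of $\cT$. Let $\Gamma$ be the circle with
diameter $[c/2,2]$. After complexification,
\[
 \Pi_\cT-P_\cT=\frac1{2\pi\mathrm i}\oint_\Gamma(\tau-B)^{-1}\,d\tau,\qquad
 \|(\tau-B)^{-1}\|\le2/c\quad\text{on }\Gamma .
\]
Let $\Lambda=\sum_\ell2^{\eps\min(\ell,n+r)}\Delta_\ell$ with
$0<\eps<\eps_0$. It commutes with $\Pi_\cT$, so \eqref{eq:block} gives
\[
 \|\Lambda B\Lambda^{-1}-B\|\le\|\Lambda G\Lambda^{-1}-G\|
 \lesssim\sum_{i\in\mathbb Z}(2^{\eps|i|}-1)2^{-\eps_0|i|}.
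\]
Fix $\eps$ so small that this bound is at most $c/4$. A Neumann series then
gives $\|\Lambda(\tau-B)^{-1}\Lambda^{-1}\|\le4/c$ on $\Gamma$, and hence
$\|\Lambda P_\cT\Lambda^{-1}\|\lesssim1$. The bound for $P_\cT$ follows,
because $\|(1-E_{n+r})\Lambda^{-1}\|\le2^{-\eps(n+r)}$ and
$\|\Lambda E_n\|\le2^{\eps n}$.
\end{proof}

From now on $\eps$ is fixed, and we also use the adjoint form of Lemma
\ref{lem:level}. For operators we write $[B,G]=BG-GB$.

\begin{lemma}\label{lem:cutoff}
Let $\chi:\Om\to[0,1]$ be Lipschitz continuous. Then
\begin{equation}\label{eq:cutoff}
 \|P(\chi\na v)\|\lesssim\|v\otimes\na\chi\|\quad\text{for all }v\in Z.
\end{equation}
If $\|\na\chi\|_{L^\infty}\lesssim2^{n-r}$ with integers $n,r\ge0$, then
\begin{equation}\label{eq:comm1}
 \|(1-E_n)[\chi,G](1-E_n)\|\lesssim2^{-\eps r/2}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\dv(\chi v)=v\cdot\na\chi$ has mean zero. Let $w$ be given by
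\eqref{eq:bog} for this function. Then $\chi v-w\in Z$ and
$\chi\na v-\na(\chi v-w)=\na w-v\otimes\na\chi$. This proves
\eqref{eq:cutoff}.

Since $[\chi,G]=P\chi G-(P\chi G)^*$, it suffices for \eqref{eq:comm1} to
bound $P\chi Gf$ when $E_nf=0$. Write $Gf=\na v$ with $v\in Z$, and put
$m=n-\lfloor r/2\rfloor$. If $m\le0$, then
$\|\na\chi\|_{L^\infty}\lesssim2^{-r/2}$, and the bound follows from
\eqref{eq:cutoff} and Friedrichs' inequality. If $m\ge1$, let
$v'=J_{\cU_m}I_{\cU_m}v\in Z$. By Lemmas \ref{lem:comp} and \ref{lem:level}
and by \eqref{eq:interp},
\begin{equation}\label{eq:split}
 \|\na v'\|\lesssim\|E_m\na v\|\lesssim2^{-\eps r/2}\|f\|,\qquad
 \|v-v'\|\lesssim2^{-m}\|f\|;
\end{equation}
the second bound holds because $I_{\cU_m}(v-v')=0$. Applying
\eqref{eq:cutoff} to $v-v'$, we get
$\|P(\chi\na v)\|\lesssim(2^{n-r-m}+2^{-\eps r/2})\|f\|
\lesssim2^{-\eps r/2}\|f\|$.
\end{proof}

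Multiplication by $\chi$ does not preserve $H_\cT$. We therefore use the Haar
multipliers
\[
 D_\varphi=\sum_{R\in\cC}\varphi_R\Delta_R=\sum_{\ell\ge0}\varphi_\ell\Delta_\ell,
 \qquad\varphi:\cC\to[0,1],
\]
which preserve every $H_\cT$. Here $\varphi_\ell$ is the function equal to
$\varphi_R$ on each $R\in\cU_\ell$; multiplication by it commutes with
$\Delta_\ell$.

\begin{lemma}[Commutator estimate]\label{lem:comm}
Let $n,r\ge0$, and suppose that $|\varphi_R-\varphi_{R'}|\lesssim2^{-r}$ for
all adjacent cells $R,R'$ of level at least $n$. Then
\[
 \|(1-E_n)[D_\varphi,G](1-E_n)\|\lesssim2^{-\eps r/4}.
\]
\end{lemma}

\begin{proof}
Let $\ell,\ell'\ge n$, $m=\min(\ell,\ell')$ and $i=|\ell-\ell'|$. Consider
the block
\[
 \Delta_\ell[D_\varphi,G]\Delta_{\ell'}
 =\Delta_\ell(\varphi_\ell G-G\varphi_{\ell'})\Delta_{\ell'}.
\]
Its norm is at most $2\|\Delta_\ell G\Delta_{\ell'}\|\lesssim2^{-\eps i}$.
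For a second bound, let $\chi$ be continuous and piecewise affine on
$\cU_m$, with value at each vertex equal to $\varphi_R$ for some
$R\in\cU_m$ containing that vertex. Then $0\le\chi\le1$ and, almost
everywhere,
\[
 |\na\chi|\lesssim2^{m-r},\qquad
 |\varphi_\ell-\chi|+|\varphi_{\ell'}-\chi|\lesssim(1+i)2^{-r}.
\]
By \eqref{eq:comm1} with $m$ in place of $n$, the norm of the block is
$\lesssim(1+i)2^{-\eps r/2}$. Take the geometric mean of the two bounds and
apply \eqref{eq:block}.
\end{proof}

Next we bound jumps by Haar coefficients. For $K\in\cK$ and $m\ge-c_0$, let
$\cN_m(K)$ be the set of cells $R$ of level $\ell(K)-m$ such that $K$ meets
the boundary of one of the $2^d$ cells of the next level in $R$. For a
sequence $b=(b_R)_{R\in\cC}$ put
\[
 (L_mb)_K=2^{-dm/2}\sum_{R\in\cN_m(K)}b_R,\qquad K\in\cK .
\]

\begin{lemma}\label{lem:jump}
The operator $L_m$ has norm $\lesssim2^{-m/2}$ both from $\ell^2(\cC)$ to
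$\ell^2(\cK)$ and from $\ell^\infty(\cC)$ to $\ell^\infty(\cK)$. If
$w\in H_\cT$ and $\|\Delta_Rw\|\le b_R$ for all $R\in\cC$, then
\[
 \jmp(w,K)\lesssim\sum_{m\ge-c_0}(L_mb)_K\quad\text{for all }K\in\cT .
\]
\end{lemma}

\begin{proof}
Each set $\cN_m(K)$ has bounded cardinality. By a comparison of volumes, each
cell belongs to $\cN_m(K)$ for $\lesssim2^{(d-1)m}$ simplices $K$. So the
row sums of $L_m$ are $\lesssim2^{-dm/2}$ and the column sums are
$\lesssim2^{(d/2-1)m}$. Both norm bounds follow.

On $K$ and its neighbours in $\cT$ we have $w=E_{\ell(K)+c_0+1}w$. Thus only
cells $R$ of level $\ell(K)-m$ with $m\ge-c_0$ contribute to the jump. For
such a cell, $\Delta_Rw$ has no jump on $\pa K$ unless $R\in\cN_m(K)$. In
that case
$\jmp(\Delta_Rw,K)\lesssim h_K^{d/2}\|\Delta_Rw\|_{L^\infty}
\lesssim2^{-dm/2}b_R$.
\end{proof}

The following property was introduced in \cite{DS} and proved there for
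conforming elements for the Poisson equation.

\begin{lemma}[Concentration]\label{lem:conc}
For every $\delta>0$ there is $C(\delta)$ with the following property. If
$\cT\le\cT'$, then some $\cS\subset\cT$ satisfies
\[
 \#\cS\le C(\delta)(\#\cT'-\#\cT),\qquad
 \eta_\cT(\cT\setminus\cS)\le\eta_{\cT'}+\delta\eta_\cT .
\]
\end{lemma}

\begin{proof}
We may assume $\cT\ne\cT'$. Let $\rho(R)$ be the graph distance from the cell
$R$ to the set $\{\hat K:K\in\cB(\cT')\setminus\cB(\cT)\}$. For an integer
$r$ with $2^r>c_0$, define
\[
 \varphi_R=\min(1,2^{-r}\rho(R)),\qquad
 \cS=\{K\in\cT:\rho(\hat K)\le2^{r+1}\}.
\]
Then $\cT\setminus\cT'\subset\cS$. By \eqref{eq:count} and the bounded
degree, $\#\cS\le C(r)(\#\cT'-\#\cT)$.

Let $z=(P_{\cT'}-P_\cT)y$. Then $Gz=0$, $z\perp Y_\cT$ and
$\|z\|\le\cG(\cT)$. The multiplier $D_\varphi$ annihilates $W_K$ for
$K\in\cB(\cT')\setminus\cB(\cT)$, so $D_\varphi z\in H_\cT$. By
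\eqref{eq:angle} and Lemma \ref{lem:comm} with $n=0$,
\begin{equation}\label{eq:far}
 (D_\varphi z,z)=((1-P_\cT)D_\varphi z,z)
 \lesssim\|[D_\varphi,G]z\|\,\|z\|\lesssim2^{-\eps r/4}\cG(\cT)^2 .
\end{equation}

Let $w=\mu\na_{\cT'}(u_{\cT'}-u_\cT)=(\Pi_{\cT'}-\Pi_\cT)\gamma-z$. Split the
sequence $(\|\Delta_Rw\|)_R$ as $b'+b''$, where $b'$ is supported in
$\{\rho<2^r\}$ and $b''$ in $\{\rho\ge2^r\}$. On the latter set
$\Delta_Rw=-\Delta_Rz$ and $\varphi_R=1$. Hence \eqref{eq:orth} and
\eqref{eq:far} give
\[
 \|b'\|_{\ell^2}\lesssim\cG(\cT),\qquad
 \|b''\|_{\ell^2}\lesssim2^{-\eps r/8}\cG(\cT).
\]
A cell in $\cN_m(K)$ has distance at most $|m|+1$ from $\hat K$. Therefore
$(L_mb')_K=0$ for $K\in\cT\setminus\cS$ and $-c_0\le m<2^r$. Lemma
\ref{lem:jump}, applied on $\cT'\supset\cT\setminus\cS$, yields
\[
 \jmp(w,\cT\setminus\cS)\lesssim\big(2^{-2^r/2}+2^{-\eps r/8}\big)\cG(\cT).
\]
Finally,
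$\eta_\cT(\cT\setminus\cS)\le\eta_{\cT'}+\mu^{-1}\jmp(w,\cT\setminus\cS)$ and
$\cG(\cT)\lesssim\eta_\cT$. Take $r$ large.
\end{proof}

\section{The maximal inequality}\label{sec:max}

This section is needed only for maximum marking. Its aim is to count the
simplices whose indicator is large at \emph{some} step of a refinement
process. Fix a finite sequence $\cT^1\le\cT^2\le\cdots$ in $\bT$ and write
$P_j=P_{\cT^j}$. No constant below depends on the sequence or on its length.

For a cell $A\in\cU_k$, let $\omega_A$ be the union of the cells of $\cU_k$
that meet $A$. Let $\cW(A)$ be the set of cells of level at least $k$ that
are contained in $\omega_A$. We first consider data located outside $\cW(A)$.
We set $\Delta_{-1}=0$.

\begin{lemma}\label{lem:RM}
Let $\beta=\eps/(12(d+1))$, $A\in\cU_k$ and $m,n\ge0$. Suppose that
$f=\Delta_{k+n-1}f$ and that $\Delta_Rf=0$ for all $R\in\cW(A)$. Then
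\[
 \sum_{R\in\cU_{k+m},\,R\subset A}\max_j\|\Delta_RP_jf\|^2
 \lesssim(m+1)^3\,2^{-\beta n}\|f\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be continuous and piecewise affine on $\cU_k$, equal to $1$ at the
vertices of $A$ and to $0$ at all other vertices. It vanishes outside
$\omega_A$, and $|\na\chi|\lesssim2^k$. Let $\varphi_R$ be the mean of $\chi$
on $R$ if $\ell(R)\ge k$, and let $\varphi_R=0$ otherwise. Put
\[
 \Phi=D_\varphi,\qquad S=G\Phi P .
\]
Then $\Phi f=0$, and $\varphi_R=1$ for all cells $R\subset A$. By
\eqref{eq:angle},
\begin{equation}\label{eq:leak}
 \|(1-P_j)\Phi z\|\lesssim\|Sz\|\quad\text{for all }z\in Y_{\cT^j}.
\end{equation}
The rest of the proof has four steps.

\smallskip\noindent{\bf Step 1.} We show that
\begin{equation}\label{eq:step1}
 \|SP_jf\|\lesssim2^{-\eps n/12}\|f\|\quad\text{for all }j .
\end{equation}
We may assume $n\ge3$. Put $r=\lfloor n/3\rfloor$ and $z=P_jf$, so that
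$Sz=-[\Phi,G]z$. Lemma \ref{lem:level} gives
$\|E_{k+2r}z\|\lesssim2^{-\eps r}\|f\|$. Since $\Phi$ commutes with every
$E_\ell$,
\[
 \|[\Phi,G](1-E_{k+2r})\|\le\|(1-E_{k+r})[\Phi,G](1-E_{k+r})\|
 +2\|E_{k+r}G(1-E_{k+2r})\|.
\]
On adjacent cells of level at least $k+r$, the values of $\varphi$ differ by
$\lesssim2^{-r}$. By Lemmas \ref{lem:comm} and \ref{lem:level}, the right-hand
side is $\lesssim2^{-\eps r/4}$. This proves \eqref{eq:step1}.

\smallskip\noindent{\bf Step 2.} We show that every orthonormal family
$(e_i)$ in $H$ satisfies
\begin{equation}\label{eq:step2}
 \sum_i\|Se_i\|^{2d}\lesssim1 .
\end{equation}
Let $r\ge1$. For $\psi\in H$, write $G\psi=\na v$ with $v\in Z$. Require that
$v$ and $\na v$ have mean zero on each cell of $\cU_{k+r}$ in $\omega_A$.
This restricts $\psi$ to a subspace of codimension $\lesssim2^{dr}$. On this
subspace, \eqref{eq:cutoff} and the Poincar\'e inequality give
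$\|P(\chi\na v)\|\lesssim2^{-r}\|\psi\|$. Moreover,
\[
 \|(\Phi-\chi)\na v\|
 =\Big\|\sum_{\ell\ge k+r}(\varphi_\ell-\chi)\Delta_\ell\na v\Big\|
 \lesssim\sum_{\ell\ge k+r}2^{k-\ell}\|\psi\|\lesssim2^{-r}\|\psi\|.
\]
Thus $\|S^*\psi\|=\|P\Phi\na v\|\lesssim2^{-r}\|\psi\|$ on the subspace. As
$\|S\|\le1$, the min-max principle shows that $S$ is compact and that its
$i$th singular value is $\lesssim i^{-1/d}$. By Jensen's inequality,
$\sum_i(S^*Se_i,e_i)^d\le\operatorname{tr}(S^*S)^d\lesssim\sum_ii^{-2}$. This
is \eqref{eq:step2}.

\smallskip\noindent{\bf Step 3.} There are $N=2^{dm}$ cells $R$ in the sum to
be estimated. For each of them choose an index $j$ at which the maximum is
attained. List the corresponding projections in increasing order, with
repetitions, as $P_{(1)},\dots,P_{(N)}$, and put $P_{(0)}=0$. For an integer
interval $I=(a,b]\subset(0,N]$ let $z_I=(P_{(b)}-P_{(a)})f$.

Consider any family of disjoint intervals. The vectors $z_I$ are orthogonal,
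and $\sum_I\|z_I\|^2\le\|f\|^2$. Let $t>0$. By \eqref{eq:step2}, the number of
intervals with $\|Sz_I\|>t\|z_I\|$ is $\lesssim t^{-2d}$. For these intervals
we use \eqref{eq:step1}. With $t=2^{-\beta n}$ we obtain
\begin{equation}\label{eq:step3}
 \sum_I\|Sz_I\|^2\lesssim\big(t^2+t^{-2d}2^{-\eps n/6}\big)\|f\|^2
 \lesssim2^{-2\beta n}\|f\|^2 .
\end{equation}

\smallskip\noindent{\bf Step 4.} For $0\le i\le dm$, let $\cD_i$ be the
partition of $(0,N]$ into $2^i$ intervals of equal length, and put
$F_i=\sum_{I\in\cD_i}(\Phi z_I,z_I)$. For $z=P_{(N)}f$ we have
$(\Phi z,f)=(z,\Phi f)=0$. Hence, by \eqref{eq:leak} and \eqref{eq:step1},
\[
 F_0=(P_{(N)}\Phi z,f)=-((1-P_{(N)})\Phi z,f)\lesssim2^{-\beta n}\|f\|^2 .
\]
Let $i<dm$, and let $I\in\cD_i$ have the halves $I^-=(a,c]$ and $I^+=(c,b]$.
Then $z_{I^-}$ lies in the range of $P_{(c)}$, and $z_{I^+}$ is orthogonal to
that range. By \eqref{eq:leak} and \eqref{eq:step3},
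\[
 F_{i+1}-F_i=-2\sum_{I\in\cD_i}(\Phi z_{I^-},z_{I^+})
 \lesssim\sum_{I\in\cD_i}\|Sz_{I^-}\|\,\|z_{I^+}\|\lesssim2^{-\beta n}\|f\|^2 .
\]
Therefore $F_i\lesssim(i+1)2^{-\beta n}\|f\|^2$. Every interval $(0,b]$ is a
disjoint union of dyadic intervals, with at most one from each $\cD_i$. By
the Cauchy--Schwarz inequality,
\[
 \sum_R\max_j\|\Delta_RP_jf\|^2
 \le(dm+1)\sum_{i=0}^{dm}\sum_{I\in\cD_i}\sum_R\|\Delta_Rz_I\|^2
 \le(dm+1)\sum_{i=0}^{dm}F_i .
\]
The last inequality uses $\varphi\ge0$ and $\varphi_R=1$ for $R\subset A$.
The lemma follows.
\end{proof}

\begin{theorem}[Maximal inequality]\label{thm:max}
For every $\delta>0$ there is $C(\delta)$ with the following property. If
$f\in H$ and $\|\Delta_Rf\|\le\lambda$ for all $R\in\cC$, then there is a
nonnegative sequence $b$ with
\[
 \max_j\|\Delta_RP_jf\|\le\delta\lambda+b_R\quad\text{for all }R\in\cC,\qquad
 \|b\|_{\ell^2(\cC)}\le C(\delta)\|f\|.
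\]
\end{theorem}

\begin{proof}
Let $A\in\cU_k$. If $k\ge1$, put $\cW^+(A)=\cW(A')$, where $A'\in\cU_{k-1}$
contains $A$. If $k=0$, put $\cW^+(A)=\cC$. In both cases
$\cW(A)\subset\cW^+(A)$. For $n\ge0$ define
\[
 f^{\rm in}_{A,n}=\sum_{\substack{R\in\cW(A)\\ \ell(R)=k+n}}\Delta_Rf,\qquad
 f^{\rm out}_{A,n}=\sum_{\substack{R\in\cW^+(A)\setminus\cW(A)\\ \ell(R)=k+n-1}}\Delta_Rf .
\]
Each sum has $\lesssim2^{dn}$ terms. For fixed $n$, a given cell occurs in
these sums for a bounded number of cells $A$. Hence
\begin{equation}\label{eq:pieces}
 \|f^{\rm out}_{A,n}\|\lesssim2^{dn/2}\lambda,\qquad
 \sum_{A\in\cC}\big(\|f^{\rm in}_{A,n}\|^2+\|f^{\rm out}_{A,n}\|^2\big)
 \lesssim\|f\|^2 .
\end{equation}
For a cell $R$ and $0\le m\le\ell(R)$, let $R^m$ be the cell of level
$\ell(R)-m$ containing $R$. The set $\cW(R)$ and the sets
$\cW^+(R^m)\setminus\cW(R^m)$ partition $\cC$, so
\[
 f=\sum_{n\ge0}f^{\rm in}_{R,n}+\sum_{n\ge0}\sum_{m=0}^{\ell(R)}f^{\rm out}_{R^m,n}.
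\]
Put
\[
 b_R^{n}=\max_j\|\Delta_RP_jf^{\rm in}_{R,n}\|,\qquad
 b_R^{m,n}=\max_j\|\Delta_RP_jf^{\rm out}_{R^m,n}\|,
\]
with $b_R^{m,n}=0$ for $m>\ell(R)$. Lemmas \ref{lem:level} and \ref{lem:RM},
together with \eqref{eq:pieces}, give
\begin{align*}
 \|b^n\|_{\ell^2}&\lesssim2^{-\eps n}\|f\|,\\
 \|b^{m,n}\|_{\ell^2}&\lesssim(m+1)^{3/2}2^{-\beta n/2}\|f\|,\\
 \|b^{m,n}\|_{\ell^\infty}&\lesssim2^{-\eps(m-n)}2^{dn/2}\lambda\qquad(m\ge n).
\end{align*}
Let $M_n=m_0+\big(1+\frac{d+2}{2\eps}\big)n$ with $m_0\ge0$. The third bound
gives
\[
 \sum_{n\ge0}\sum_{m>M_n}\|b^{m,n}\|_{\ell^\infty}
 \lesssim2^{-\eps m_0}\sum_{n\ge0}2^{-n}\lambda .
\]
Choose $m_0=m_0(\delta)$ so that the left-hand side is at most
$\delta\lambda$. Then $b=\sum_n\big(b^n+\sum_{m\le M_n}b^{m,n}\big)$ satisfies
the pointwise bound. By the first two bounds,
\[
 \|b\|_{\ell^2}\lesssim\sum_{n\ge0}\big(2^{-\eps n}+(M_n+1)^{5/2}2^{-\beta n/2}\big)\|f\|
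 \le C(\delta)\|f\|.\qedhere
\]
\end{proof}

\begin{lemma}[Number of large indicators]\label{lem:large}
Let $\cT=\cT^1$ and $\lambda=\max_{K\in\cT}\eta_\cT(K)$. For every $t>0$,
\[
 \#\{K\in\cK:\ K\in\cT^j\text{ and }\eta_{\cT^j}(K)\ge t\lambda\text{ for some }j\}
 \le C(t)\,\eta_\cT^2/\lambda^2 .
\]
\end{lemma}

\begin{proof}
Let $f=f_\cT$ be the field of Lemma \ref{lem:res}, and let $R\in\cU_\ell$.
For $K\in\cT$, the field $\mathbf 1_Kf$ has mean zero. Therefore
$\Delta_R(\mathbf 1_Kf)=0$ unless $K$ has generation less than $d(\ell+1)$
and its interior meets $R$. At most $2^d$ elements of $\cT$ have these
properties. Hence $\|\Delta_Rf\|\lesssim\lambda$ for all cells $R$.

Since $P_jf=P_jPf=P_jy-P_\cT y$, formula \eqref{eq:rep} gives
\[
 w_j:=\mu\na_{\cT^j}(u_{\cT^j}-u_\cT)=\Pi_{\cT^j}(\gamma-\Pi_\cT\gamma)-P_jf .
\]
We have
$\|\Delta_R\Pi_{\cT^j}(\gamma-\Pi_\cT\gamma)\|\le\|\Delta_R(\gamma-\Pi_\cT\gamma)\|$.
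By \eqref{eq:gamma} and Theorem \ref{thm:max}, for each $\delta>0$ there is a
sequence $b$, independent of $j$, with
\[
 \|\Delta_Rw_j\|\le\delta\lambda+b_R,\qquad\|b\|_{\ell^2}\le C(\delta)\eta_\cT .
\]
For $K\in\cT^j$, Lemma \ref{lem:jump} now yields
\[
 \eta_{\cT^j}(K)\le\zeta_\cT(K)+\mu^{-1}\jmp(w_j,K)\le C\delta\lambda+\tilde b_K,
 \qquad\tilde b_K=\zeta_\cT(K)+C\sum_m(L_mb)_K,
\]
with $C$ independent of $\delta$. By \eqref{eq:reduction} and Lemma
\ref{lem:jump}, the sum of $\tilde b_K^2$ over $\cK\setminus\cB(\cT)$ is at
most $C'(\delta)\eta_\cT^2$. Take $\delta=t/(2C)$. Every simplex that we
count then has $\tilde b_K\ge t\lambda/2$, and Chebyshev's inequality
completes the proof.
\end{proof}

\section{The instance optimality of the ANFEM}\label{sec:opt}

We now compare the adaptive meshes with an arbitrary competitor. The next
lemma bounds the \emph{sum} of the sizes of minimal bulk sets along a chain
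of meshes by the size of one competitor.

\begin{lemma}\label{lem:chain}
For every $\theta\in(0,1)$ there are $\kappa\in(0,1)$ and $C_\theta$ with the
following property. Let $\cT^1\le\dots\le\cT^m$ and $\cT$ be meshes in $\bT$
with
\[
 \cG(\cT^{i+1})\le\kappa\cG(\cT^i)\quad(1\le i<m),\qquad
 \cG(\cT)\le\kappa\cG(\cT^m).
\]
Then $\sum_{i=1}^mn_\theta(\cT^i)\le C_\theta(\#\cT-\#\cT_0)$.
\end{lemma}

\begin{proof}
Put $\cT^{m+1}=\cT^m\vee\cT$. For $1\le i\le m$, both $\cG(\cT^{i+1})$ and
$\cG(\cT)$ are then at most $\kappa\cG(\cT^i)$. Define
\[
 \widetilde\cT^i=\cT^i\vee(\cT^{i+1}\wedge\cT).
\]
By the monotonicity of $\cG$ and Lemmas \ref{lem:equiv} and \ref{lem:meet},
\[
 \eta_{\widetilde\cT^i}\lesssim\cG(\cT^{i+1}\wedge\cT)\lesssim\kappa\,\eta_{\cT^i}.
\]
Let $\delta=\frac12(1-\theta)^{1/2}$, and fix $\kappa$ so small that
$\eta_{\widetilde\cT^i}\le\delta\eta_{\cT^i}$. Lemma \ref{lem:conc} for
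$\cT^i\le\widetilde\cT^i$ gives a set $\cS$ with
$\eta_{\cT^i}(\cT^i\setminus\cS)^2\le(1-\theta)\eta_{\cT^i}^2$. By
\eqref{eq:count} and (M3),
\[
 n_\theta(\cT^i)\le\#\cS\le C(\delta)(\#\widetilde\cT^i-\#\cT^i)
 =C(\delta)\,\#\Big(\cB(\cT)\cap\big(\cB(\cT^{i+1})\setminus\cB(\cT^i)\big)\Big).
\]
The sets on the right are disjoint subsets of $\cB(\cT)$. Sum over $i$.
\end{proof}

\begin{theorem}[Instance optimality]\label{thm:main}
Let $d\ge2$, and let $(\cT_k)$ be generated by Algorithm \ref{alg}, either
with rule {\rm(B)} and any $\theta\in(0,1)$, or with rule {\rm(X)} and any
$\vartheta\in(0,1]$. There are constants $C_1,C_2,C_3$, depending only on
$\cT_0$, $\mu$ and the parameters of the rule, such that for all $k\ge0$ and
all $\cT\in\bT$,
\begin{align}
 \#\cT_k-\#\cT_0\ge C_1(\#\cT-\#\cT_0)\quad&\Longrightarrow\quad
   \err(\cT_k)\le C_2\,\fE(\cT),\label{eq:main1}\\
 \#\cT_k\ge C_3\,\#\cT\quad&\Longrightarrow\quad
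   \err(\cT_k)\le\fE(\cT).\label{eq:main2}
\end{align}
\end{theorem}

\begin{proof}
In this proof constants may depend on the parameters of the rule. Write
$\cG_j=\cG(\cT_j)$. Let $\kappa$ be given by Lemma \ref{lem:chain}, for the
parameter $\theta$ under rule (B) and for the parameter $1/2$ under rule (X).
The main point is the implication
\begin{equation}\label{eq:claim}
 \cG(\cT)\le\kappa\cG_k\quad\Longrightarrow\quad
 \sum_{j=0}^k\#\cM_j\lesssim\#\cT-\#\cT_0 .
\end{equation}

\smallskip\noindent{\bf Step 1.} We prove \eqref{eq:claim} for rule (B). By
Theorem \ref{thm:linear} there is an integer $L\lesssim1$ with
$\cG_{j+L}\le\kappa\cG_j$ for all $j$. Split $\{0,\dots,k\}$ into residue
classes modulo $L$, and apply Lemma \ref{lem:chain} to each nonempty class.
This gives
\[
 \sum_{j=0}^k\#\cM_j\le C_{\rm mark}\sum_{j=0}^kn_\theta(\cT_j)
 \le C_{\rm mark}LC_\theta(\#\cT-\#\cT_0).
\]

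\smallskip\noindent{\bf Step 2.} We prove \eqref{eq:claim} for rule (X). Let
$\lambda_j=\max_{K\in\cT_j}\eta_{\cT_j}(K)>0$. Put $a_0=0$, and let
$a_{i+1}$ be the first index $j\in(a_i,k]$ with $\lambda_j<\lambda_{a_i}/2$,
as long as there is one. The indices $a_i$ are the left endpoints of
intervals that partition $\{0,\dots,k\}$. In the interval starting at $a_i$,
each marked element has indicator at least $\vartheta\lambda_{a_i}/2$. No
simplex is marked twice. Lemma \ref{lem:large} with $t=\vartheta/2$ and Lemma
\ref{lem:equiv} therefore give
\begin{equation}\label{eq:phases}
 \sum_{j=0}^k\#\cM_j\lesssim\sum_i\cG_{a_i}^2/\lambda_{a_i}^2 .
\end{equation}
For $n\ge0$, let $\mathcal A_n$ be the set of those $a_i$ with
$\kappa^{n+1}\cG_0<\cG_{a_i}\le\kappa^n\cG_0$. If $\mathcal A_n$ is not
empty, let $j_n$ be its largest member. Since
$\lambda_{a_{i+1}}<\lambda_{a_i}/2$,
\[
 \sum_{a\in\mathcal A_n}\frac{\cG_a^2}{\lambda_a^2}
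 \le\frac4{3\kappa^2}\,\frac{\cG_{j_n}^2}{\lambda_{j_n}^2}
 \lesssim n_{1/2}(\cT_{j_n}).
\]
The last step uses $n_{1/2}(\cT_j)\lambda_j^2\ge\eta_{\cT_j}^2/2$. If
$n'\ge n+2$, then $\cG_{j_{n'}}\le\kappa\cG_{j_n}$, and in particular
$j_{n'}>j_n$. So Lemma \ref{lem:chain} applies to the meshes $\cT_{j_n}$
with $n$ even, and to those with $n$ odd. Together with \eqref{eq:phases}
this proves \eqref{eq:claim}.

\smallskip\noindent{\bf Step 3.} Suppose that $\cG(\cT)\le\kappa\cG_k$. Then
$\cT\ne\cT_0$, because $0<\cG_k\le\cG_0$. By \eqref{eq:claim} and (M4), we
have $\#\cT_k-\#\cT_0<C_1(\#\cT-\#\cT_0)$ for a suitable $C_1$. Hence the
hypothesis of \eqref{eq:main1} implies $\cG_k<\kappa^{-1}\cG(\cT)$. Lemma
\ref{lem:equiv} gives \eqref{eq:main1}.

\smallskip\noindent{\bf Step 4.} Any $\cT\in\bT$ is reached from $\cT_0$ in
at most $\#\cB(\cT)$ steps, each of which marks one element of $\cB(\cT)$.
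So (M4) gives $\#\Refine(\cT,\cT)\lesssim\#\cT$. Starting from $\cT$, mark
all elements and refine, and repeat this a fixed number of times. By Theorem
\ref{thm:linear} with $\theta=1$ and Lemma \ref{lem:equiv}, we obtain a mesh
$\cT^+$ with $\fE(\cT^+)\le\fE(\cT)/C_2$ and $\#\cT^+\le C'\#\cT$. Put
$C_3=C_1C'+1$. If $\#\cT_k\ge C_3\#\cT$, then
$\#\cT_k-\#\cT_0\ge C_1\#\cT^+$. Now \eqref{eq:main1} for $\cT^+$ gives
\eqref{eq:main2}.
\end{proof}

\begin{remark}[Rates]
For real $N>0$ let $\fE_N=\min\{\fE(\cT):\cT\in\bT,\ \#\cT-\#\cT_0\le N\}$,
and let $|u,p,g|_s=\sup_{N>0}N^s\fE_N$. By \eqref{eq:main1}, for all $s>0$
and $k\ge1$,
\[
 \err(\cT_k)\le C_2C_1^s\,|u,p,g|_s\,(\#\cT_k-\#\cT_0)^{-s}.
\]
For $d=2$, rule (B) and small $\theta$, this is the optimality theorem of
\cite{HuXu}.
\end{remark}

\begin{remark}[Equivalent indicators]\label{rem:equiv}
Theorem \ref{thm:main} remains true if the marking uses indicators that are
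uniformly equivalent to $\eta_\cT(K)$, such as
$(h_K^2\|g\|_K^2+\jmp(\na_\cT u_\cT,K)^2)^{1/2}$. Under rule (X) this only
changes $\vartheta$. Under rule (B), the marked set satisfies the bulk
criterion for $\eta_{\cT_k}$ with some $\theta_1>0$, and
$\#\cM_k\le C_{\rm mark}n_{\theta_2}(\cT_k)$ with some $\theta_2<1$. In Step
1 one then uses Theorem \ref{thm:linear} with $\theta_1$ and Lemma
\ref{lem:chain} with $\theta_2$.
\end{remark}

\begin{remark}[The parameter ranges are sharp]\label{rem:sharp}
Fix $x_0\in\Om$ and a unit vector $e$. Let $B_t$ be the ball of radius $t$
about $x_0$, and take $g=(t+|B_t|^{-1/2}\mathbf 1_{B_t})e$ with small $t>0$.
All indicators are positive. So $\theta=1$ forces all elements to be marked,
and $\vartheta=0$ permits it. The resulting meshes do not depend on $t$ and
satisfy $\#\cT_k\ge2^k$ and $\cT_k\le\cU_k$. Thus
$\err(\cT_k)\gtrsim\|h_{\cT_k}g\|\gtrsim2^{-k}$. On the other hand, let $\cT$
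be obtained from $\cT_0$ by marking the elements that contain $x_0$, $2dk$
times in succession. Then $\#\cT\lesssim k+1$ by (M4). As $t\to0$ we have
$g\to0$ in $H^{-1}(\Om)^d$, hence $(u,p)\to0$ in $V\times Q$, and so
$\limsup_{t\to0}\fE(\cT)\lesssim4^{-k}$. Taking $k$ large shows that Theorem
\ref{thm:main} fails for $\theta=1$ and for $\vartheta=0$.
\end{remark}

\appendix
\section{The conforming linear element}\label{app}

Let $u\in H_0^1(\Om)$ solve $-\Delta u=g$ with $0\ne g\in L^2(\Om)$. Let
$u_\cT$ be its Galerkin approximation in the space $V^c_\cT\subset H_0^1(\Om)$
of continuous piecewise affine functions. For vector fields $w$ put
\[
 \jmp(w,K)^2=h_K\|[w\cdot\nu]\|_{\pa K\setminus\pa\Om}^2,
\]
and define $\eta_\cT(K)$ as before. In this setting we let
$\err(\cT)^2=\fE(\cT)^2=\|\na(u-u_\cT)\|^2+\osc(\cT)^2$.

\begin{theorem}
Theorem \ref{thm:main} and Remark \ref{rem:equiv} hold for this
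discretization.
\end{theorem}

\begin{proof}
Take $H=L^2(\Om)^d$ and $Y=\na H_0^1(\Om)$, so that
$Y_\cT=Y\cap H_\cT=\na V^c_\cT$. Define $P$, $P_\cT$ and $G=1-P$ as before.
Then \eqref{eq:rep} and \eqref{eq:gamma} hold with $\mu=1$, $\gamma=0$ and
$y=-\na u$, and \eqref{eq:orth} follows. Lemma \ref{lem:equiv} is the
classical reliability and efficiency of the residual estimator
\cite{Verfuerth}. The estimates \eqref{eq:inverse} and \eqref{eq:reduction}
and Lemma \ref{lem:jump} hold for normal jumps with the same proofs.

Apart from these facts, Sections \ref{sec:conv}--\ref{sec:opt} use the
discretization only through \eqref{eq:angle}, \eqref{eq:rel}, Lemmas
\ref{lem:res} and \ref{lem:meet}, \eqref{eq:comm1} and \eqref{eq:step2}. We
verify these in turn.

Let $I^c_\cT v\in V^c_\cT$ be the nodal average of the scalar face mean
interpolant $I_\cT v$. Let $\widetilde\omega_K$ be the patch formed by two
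layers of elements around $K$. From \eqref{eq:interp}, \eqref{eq:average} and
\eqref{eq:eff}, read with the tangential jumps of Section \ref{sec:method},
we obtain
\begin{equation}\label{eq:veeser}
 h_K^{-1}\|v-I^c_\cT v\|_K+\|\na(v-I^c_\cT v)\|_K
 \lesssim\|\na v-\Pi_\cT\na v\|_{\widetilde\omega_K};
\end{equation}
compare \cite{Veeser}. From \eqref{eq:average} and \eqref{eq:inverse} we also
have $\|\na I^c_\cT v\|\lesssim\|\Pi_\cT\na v\|$.

Let $z\in H_\cT$ and $Pz=\na v$. By \eqref{eq:veeser},
$\|z-P_\cT z\|\le\|z-\na I^c_\cT v\|\lesssim\|z-\na v\|$. This is
\eqref{eq:angle}, which implies \eqref{eq:local} and Lemma \ref{lem:meet}.
For any $v\in H_0^1(\Om)$, integration by parts, the trace inequality and
\eqref{eq:veeser} give
\[
 (z-P_\cT z,\na v)=(z-P_\cT z,\na(v-I^c_\cT v))
 \lesssim\jmp(z-P_\cT z,\cT)\|\na v\|.
\]
This is \eqref{eq:rel}.

In the same way, Galerkin orthogonality gives
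$(y-P_\cT y,\na v)=\sum_{K\in\cT}r_K(v)$. Here $r_K(v)$ is the element and
face residual of $K$ tested with $v-I^c_\cT v$, and
\[
 |r_K(v)|\lesssim\eta_\cT(K)\|\na v-\Pi_\cT\na v\|_{\widetilde\omega_K}.
\]
By the Riesz representation theorem, $r_K(v)=(f_K,\na v)$ for some $f_K$
supported in $\widetilde\omega_K$ with $\Pi_\cT f_K=0$ and
$\|f_K\|\lesssim\eta_\cT(K)$. The field $f_\cT=\sum_Kf_K$ has the properties
stated in Lemma \ref{lem:res}.

Finally, the product rule gives $\|G(\chi\na v)\|\le\|v\na\chi\|$ for
$v\in H_0^1(\Om)$. This is \eqref{eq:cutoff} with $P$ and $G$ exchanged. If
$E_nf=0$ and $Pf=\na v$, then $v'=I^c_{\cU_m}v$ satisfies \eqref{eq:split}.
So the proof of Lemma \ref{lem:cutoff} bounds $G\chi P(1-E_n)$, and
\eqref{eq:comm1} follows from $[\chi,G]=(G\chi P)^*-G\chi P$. In Step 2 of
the proof of Lemma \ref{lem:RM}, write $P\psi=\na v$. The same conditions on
$v$ then give $\|S\psi\|=\|G\Phi\na v\|\lesssim2^{-r}\|\psi\|$, and
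\eqref{eq:step2} follows as before.
\end{proof}

\end{document}
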